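# Dimension-free regularity for second order backward SDE and fully nonlinear equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bounded change of drift gives an equivalent law, with bounds that do not depend on the dimension. A change of volatility gives a singular law. We show that equivalence is restored by averaging the marginals in time, again with bounds independent of the dimension, provided the diffusion matrix is uniformly elliptic and at bounded Hilbert–Schmidt distance from the identity. No smallness or continuity is required. We deduce dimension-free forms of the Krylov–Safonov theorem, of the $C^{1,\alpha}$ estimate for non-convex equations, and of the Evans–Krylov theorem. The Hilbert–Schmidt condition is sharp among Schatten classes. The results apply to second order backward SDEs with random terminal time and measurable data.

## 1 Introduction

Let $W$ be a $d$-dimensional Brownian motion. By Girsanov's theorem, adding an adapted drift bounded by $L$ produces an equivalent law on $[0,T]$, and both relative entropies are at most $L^2T/2$. The dimension plays no role. This fact underlies the backward SDEs of Pardoux & Peng [20], including the random horizon theory of Darling & Pardoux [10]. It is one reason why semilinear equations can be handled in high and in infinite dimension.

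Second order backward SDEs (2BSDEs) were designed to do the same for fully nonlinear equations. They were introduced by Cheridito, Soner, Touzi & Victoir [7] and by Soner, Touzi & Zhang [25]. Possamaï, Tan & Zhou [22] treated measurable data, and Possamaï, Rodrigues & Saplaouras [21] allow for jumps. Lin, Ren, Touzi & Yang [18] reached random horizons, and thereby elliptic equations.

In these works the volatility varies, the laws are mutually singular, and Girsanov's theorem is lost. The wellposedness estimates remain free of $d$, but they give no regularity. Continuity of the value function and existence of its Hessian have to be imported from the theorems of Krylov & Safonov [16] and of Evans [12] and Krylov [15]. The exponents and constants of these theorems depend on $d$. This is so even if the diffusion matrix differs from the identity by a matrix of rank one.

Our main contribution is a substitute for Girsanov's theorem, from which the regularity theory follows with no dependence on $d$. Let $X$ be any continuous martingale whose diffusion matrix satisfies
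$$a_t\ge\lambda I,\qquad |a_t-I|_{\rm HS}\le L .$$
Let $\mu_t$ and $\gamma_t$ be the laws of $X_t$ and $W_t$. We prove that
$$\frac1T\int_0^T\big[H(\mu_t|\gamma_t)+H(\gamma_t|\mu_t)\big]dt\le C(\lambda,L).$$
We then obtain Hölder, $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates that depend only on $(\lambda,L)$. The class covers, for instance, volatility uncertainty in a fixed number of factors with arbitrary adapted loadings, whatever the number of assets.

With constants depending on $d$, these statements are classical. See [15, 16] and Fabes & Stroock [14], and Fernández-Real [26] for the limits of regularity beyond $C^{2,\alpha}$. The dimension-free estimates known to us are perturbative. They need either a smallness condition, as in Cordes [9], or continuity of the coefficients, as in Priola & Wang [23] and Athreya, Bass & Perkins [2]. At a fixed time $T$, Eldan, Mikulincer & Zhai [11] bound the entropy by $\int_0^T\mathbb E|a_t^{1/2}-I|_{\rm HS}^2\,(T-t)^{-1}dt$, which diverges in our setting. We know of no earlier dimension-free result for measurable coefficients and arbitrary $L$.

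The proof uses contact points with paraboloids, as in Cabré [4] and Savin [24]. We measure them against a Gaussian, through the transport computation of Cordero-Erausquin [8]; see also [1, 3] for related computations. Covering lemmas are not available uniformly in $d$. Mooney [19] avoided them in fixed dimension by varying the opening of the paraboloids, and we also vary the opening. The new point is that each point of space-time contributes to the entropy essentially at one opening only, so that the contributions can be summed. The second order estimate follows the general plan of Caffarelli & Silvestre [6], with Gaussian averages in place of balls.

Section 2 fixes the notation and Section 3 states the results. Sections 4, 5 and 6 prove the occupation, Hölder and second order estimates. Section 7 returns to 2BSDEs.

## 2 Preliminaries

### 2.1 Canonical space

Let $X$ be the canonical process on the continuous $\mathbb R^d$-valued paths starting at $0$. We write $|\cdot|$ for the Euclidean norm of vectors, matrices and tensors, so that $|M|$ is the Hilbert–Schmidt norm of a matrix $M$. We set $a:M={\rm Tr}[aM]$. Fix $\lambda\in(0,1]$ and $L\ge1$, and let
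$$\mathcal A:=\{a\in\mathbb S^d:\ a\ge\lambda I,\ |a-I|\le L\},\qquad F^-(M):=\min_{a\in\mathcal A}\tfrac12a:M,\qquad F^+(M):=\max_{a\in\mathcal A}\tfrac12a:M .$$
**Unless stated otherwise, all constants $C,c$ and all exponents depend only on $(\lambda,L)$.**

Let $\mathcal P$ be the set of martingale laws under which $d\langle X\rangle_t=\widehat a_tdt$ with $\widehat a_t\in\mathcal A$. Under $\mathbb P\in\mathcal P$, the process $W:=\int\widehat a^{-1/2}dX$ is a Brownian motion, and $|\widehat a^{1/2}-I|\le L$. The Itô isometry and the BDG inequality in Hilbert space give
$$\mathbb E^{\mathbb P}|X_r-W_r|^2\le L^2r,\qquad \mathbb E^{\mathbb P}|X_r-a^{1/2}W_r|^4\le Cr^2\quad\text{for }a\in\mathcal A. \tag{2.1}$$
We denote by $\mu_r$ the law of $X_r$, and by $\gamma_r$ the law $N(0,rI)$ or its density.

### 2.2 Averages and entropy

For $z=(t,x)$ and $s>0$, set
$$\langle\varphi\rangle^{\mathbb P}_{z,s}:=\frac1s\int_0^s\mathbb E^{\mathbb P}\big[\varphi(t+r,x+X_r)\big]dr .$$
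The superscript $a\in\mathcal A$ stands for the law of $a^{1/2}W$. Its semigroup is $S^a_s$, and $S_s:=S^I_s$. Bessel's inequality for Hermite polynomials gives
$$|D^kS_s\varphi|^2\le k!\,s^{-k}S_s(\varphi^2). \tag{2.2}$$

The relative entropy of two probability measures satisfies
$$\int\varphi\,d\nu\le H(\nu|\gamma)+\log\int e^\varphi d\gamma\le H(\nu|\gamma)+\int(e^\varphi-1)\,d\gamma. \tag{2.3}$$
On an open subset of a Euclidean space, $H(\nu|\gamma)$ is the smallest constant for which the first inequality holds for all $\varphi\in C_c^\infty$. Taking $\varphi=-\mathbf 1_E$ yields
$$\gamma(E)\le2\nu(E)+2H(\nu|\gamma). \tag{2.4}$$

A function $\varphi$ on $\mathbb R^d$ has *modulus $(A,B)$* if $|\varphi(y)-\varphi(y')|\le A+B|y-y'|$ for all $y,y'$. In that case
$$\ell(y):=\inf_{y'}\{\varphi(y')+B|y-y'|\}\ \text{ is $B$-Lipschitz, and }\ 0\le\varphi-\ell\le A. \tag{2.5}$$

## 3 Main results

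### 3.1 Occupation measures

**Theorem 3.1.** *There are $\delta\in(0,1)$ and $C$ such that, for all $d$, $\mathbb P\in\mathcal P$, $z$ and $s>0$:*

*(i) $\displaystyle\frac1s\int_0^s\big[H(\mu_r|\gamma_r)+H(\gamma_r|\mu_r)\big]dr\le C$;*

*(ii) $\langle f^\delta\rangle^I_{z,s}\le C\big(\langle f\rangle^{\mathbb P}_{z,s}\big)^\delta$ for every Borel function $f\ge0$.*

**Remark 3.2.** The time average is necessary: $\mu_r$ can be singular at a given time, even for $d=1$ (Fabes & Kenig [13]). The Hilbert–Schmidt bound is also necessary, since a constant matrix $a$ gives $H(\mu_r|\gamma_r)=\frac12({\rm Tr}\,a-d-\log\det a)$.

**Remark 3.3.** The theorem holds for $d=\infty$, with $X$ valued in $\mathbb R^{\mathbb N}$ and $\widehat a_t$ acting on $\ell^2$. Indeed, the first $n$ coordinates have a law in $\mathcal P$. Entropies are increasing limits of the entropies of these projections, and (ii) extends from cylindrical functions by density. Hence the occupation measure of $X$ is equivalent to that of the cylindrical Brownian motion.

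### 3.2 Hölder continuity

**Theorem 3.4.** *There are $\alpha\in(0,1)$ and $C$ with the following property. Let $u$ be bounded and universally measurable on $[0,1]\times\mathbb R^d$, and let $K\ge0$. Assume that, for all $z=(t,x)$ and $0<s\le1-t$,*
$$\inf_{\mathbb P\in\mathcal P}\langle u\rangle^{\mathbb P}_{z,s}-K\sqrt s\ \le\ u(z)\ \le\ \sup_{\mathbb P\in\mathcal P}\langle u\rangle^{\mathbb P}_{z,s}+K\sqrt s. \tag{3.1}$$
*Then*
$$|u(t,x)-u(t,x')|\le C(\|u\|_\infty+K)\,|x-x'|^\alpha\quad\text{for all }t\le\tfrac12\text{ and }x,x'\in\mathbb R^d.$$
*Condition (3.1) holds if $u$ is bounded, continuous, and satisfies in the viscosity sense*
$$\partial_tu+F^+(D^2u)\ge-K,\qquad \partial_tu+F^-(D^2u)\le K. \tag{3.2}$$

In particular, this covers $\partial_tu+\frac12a(t,x):D^2u=f$ with $f$ bounded and $a$ merely measurable with values in $\mathcal A$.

**Example 3.5** (Sharpness). No dimension-free modulus of continuity exists if $a-I$ is only bounded in a Schatten norm of order $q>2$.

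Fix $\eta\in(0,1)$ and a smooth odd function $\vartheta:\mathbb R\to[-1,1]$ equal to $1$ on $[\eta/2,\infty)$. Set
$$\zeta(t,x):=\frac{|x|^2-d(1+t)}{\sqrt d},\qquad a(t,x):=\Big(1+\tfrac12d^{-1/q}\vartheta\big(\zeta(t,x)\big)\Big)I .$$
Then $a\ge I/2$, and the Schatten $q$-norm of $a-I$ is at most $1/2$. Let $u$ be the bounded solution of $\partial_tu+\frac12a:D^2u=0$ with $u(1,\cdot)=\vartheta(\zeta(1,\cdot))$. Choose $x_\pm$ on a common ray with $\zeta(0,x_\pm)=\pm\eta$. Then $|x_+-x_-|\le2\eta$.

Along the diffusion started at $x_\pm$, we have $d\zeta=V\vartheta(\zeta)dt+dM$. Here $V=\frac12d^{1/2-1/q}$, and $M$ is a martingale with $\mathbb EM_t^2\le Ct$ for a universal $C$. For $|\zeta|$ to reach $\eta/2$ before time $1$, we need
$$\sup_{[0,V^{-1/2}]}|M|\ge\eta/2\qquad\text{or}\qquad\sup_{[0,1]}|M|\ge V^{1/2}.$$
By Doob's inequality, both probabilities vanish as $d\to\infty$. Hence $u(0,x_\pm)\to\pm1$, although $\eta$ is arbitrary.

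### 3.3 Fully nonlinear equations

**Assumption 3.6.** The function $F:\mathbb S^d\to\mathbb R$ satisfies:

(i) *Lipschitz:* $M\mapsto F(M)-\frac12{\rm Tr}\,M$ is $\frac L2$-Lipschitz for the Hilbert–Schmidt norm;

(ii) *Elliptic:* $F(M+M')-F(M)\ge\frac\lambda2{\rm Tr}\,M'$ whenever $M'\ge0$.

Equivalently, $2DF\in\mathcal A$ almost everywhere. A non-convex example is $\frac12{\rm Tr}\,M+\kappa(\lambda_{\max}(M)+\lambda_{\min}(M))$, for any $\kappa>0$ and $L$ depending only on $\kappa$.

**Theorem 3.7.** *There are $\alpha\in(0,1)$ and $C$ with the following property. Under Assumption 3.6, let $u$ be a bounded viscosity solution of $\partial_tu+F(D^2u)=0$ on $[0,1)\times\mathbb R^d$. Set $U:=\|u\|_\infty+|F(0)|$. Then, for $t\le\frac12$ and $x\ne x'$:*

*(i) $\displaystyle |Du(t,x)|+\frac{|Du(t,x)-Du(t,x')|}{|x-x'|^\alpha}\le CU$;*

*(ii) if $F$ is convex or concave, $\displaystyle |D^2u(t,x)|+\frac{|D^2u(t,x)-D^2u(t,x')|}{|x-x'|^\alpha}\le CU$.*

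We emphasize that (ii) controls the Hilbert–Schmidt norm of the Hessian. No modulus in time is claimed, since $\partial_tu$ can be of order $\sqrt d$ already for the heat equation.

## 4 Estimates on occupation measures

### 4.1 Auxiliary inequality

Set
$$\theta:=\frac\lambda4,\qquad N:=1+\frac{20L^2}{\lambda^2},\qquad \psi(r):=Lr\,\mathbf 1_{\{r\le N\}},\qquad q(R):={\rm Tr}\big[R^2(I+R)^{-1}\big].$$

**Lemma 4.1.** *For $a\in\mathcal A$ and symmetric $R>-I$, we have $q(R)\ge|R|-1$ and*
$$(I-a):R\le(1-2\theta)\,q(R)+\psi(|R|).$$

*Proof.* First, $q(R)\ge|R|^2/(1+|R|)\ge|R|-1$. If $|R|\le N$, the second claim follows from the Cauchy–Schwarz inequality.

Let $|R|>N$. Let $r_i$ be the eigenvalues of $R$, and $b_i$ the diagonal entries of $I-a$ in an eigenbasis of $R$. Then $b_i\le1-4\theta$ and $\sum b_i^2\le L^2$. If $r_i\ge1/\theta$, then
$$b_ir_i\le(1-4\theta)r_i\le(1-3\theta)\frac{r_i^2}{1+r_i}.$$
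Otherwise $1+r_i\le5/\lambda$. As $1-3\theta\ge1/4$, Young's inequality gives
$$b_ir_i\le(1-3\theta)\frac{r_i^2}{1+r_i}+\frac{5b_i^2}{\lambda}.$$
Summing, $(I-a):R\le(1-3\theta)q(R)+5L^2/\lambda$. Finally $5L^2/\lambda=\theta(N-1)\le\theta q(R)$. ∎

### 4.2 A priori estimate

Let $f$ be the sum of a constant and a function in $C_c^\infty((0,1)\times\mathbb R^d)$. Let $u$ be the bounded solution of
$$\partial_tu+F^-(D^2u)+f=0,\qquad u(1,\cdot)=0. \tag{4.1}$$
The operator is concave and uniformly elliptic. By the classical Evans–Krylov theory [15], the derivatives $\partial_tu$, $Du$ and $D^2u$ are bounded and continuous. Their bounds depend on $d$ and are used only qualitatively. By Itô's formula,
$$u(0,0)\le\langle f\rangle^{\mathbb P}_{(0,0),1}\quad\text{for all }\mathbb P\in\mathcal P. \tag{4.2}$$

**Proposition 4.2.** *Let $\varepsilon\in(0,1]$ and $\varepsilon_t:=\varepsilon t^{\theta/2}$. There are probability measures $\nu_t$ on $\mathbb R^d$ and numbers $Q_t\ge\nu_t(\varepsilon_t|D^2u(t,\cdot)|>2)$ such that, with $H_t:=H(\nu_t|\gamma_t)$,*
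$$\int_0^1\Big[\frac{\theta}{2\varepsilon_t}(Q_t+H_t)+\int f\,d\nu_t\Big]dt\ \le\ u(0,0)+\int_0^1\frac1{2\varepsilon_t}\int\psi\big(\varepsilon_t|D^2u|\big)\,d\nu_t\,dt. \tag{4.3}$$

*Proof.* **1.** Define
$$w(t,y):=\min_x\Big\{u(t,x)+\frac{|x-y|^2}{2\varepsilon_t}\Big\}.$$
This function is bounded and Lipschitz in $y$. It is locally Lipschitz in $t\in(0,1]$, uniformly in $y$.

Fix $t$. The function $\chi(y):=|y|^2/2-\varepsilon_tw(t,y)$ is convex. For almost every $y$, the minimizer is unique and equals
$$\xi=D\chi(y)=y-\varepsilon_tDw(t,y).$$
It satisfies $\Psi(\xi)=y$, where $\Psi(x):=x+\varepsilon_tDu(t,x)$. Put $R:=\varepsilon_tD^2u(t,\xi)$. By Alexandrov's theorem we may differentiate the identity $\Psi(\xi)=y$ at almost every $y$. This gives $I+R>0$ and $D^2\chi=(I+R)^{-1}$.

Let $\mathbb E$ denote integration in $y$ under $\gamma_t$, and let $\nu_t$ be the law of $\xi$. With $\Delta w$ taken in the sense of distributions, set
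$$D_t:=\mathbb E|\xi-y|^2,\qquad Q_t:=\mathbb E\,{\rm Tr}R-\varepsilon_t\int\gamma_t\,\Delta w .$$
We have $\varepsilon_t\Delta w=d-\Delta\chi$, and the singular part of $\Delta\chi$ is nonnegative. Therefore
$$Q_t\ge\mathbb E\,{\rm Tr}\big[R-I+(I+R)^{-1}\big]=\mathbb E\,q(R).$$
By Lemma 4.1, $q(R)\ge1$ when $|R|>2$. This gives the stated lower bound on $Q_t$.

**2.** The $C^1$ map $\Psi$ is injective on the range of $\xi$. By the area formula, $\nu_t$ is absolutely continuous, and
$$\log\frac{d\nu_t}{d\gamma_t}(\xi)=\log\det(I+R)+\frac{|\xi|^2-|y|^2}{2t}.$$
Now $\log\det(I+R)\le{\rm Tr}R$ and $|\xi|^2-|y|^2=|\xi-y|^2-2\varepsilon_t\,y\cdot Dw$. Gaussian integration by parts gives $\mathbb E[y\cdot Dw]=t\int\gamma_t\Delta w$. Hence
$$H_t\le Q_t+\frac{D_t}{2t}. \tag{4.4}$$

**3.** Let $V(t):=\int w(t,\cdot)\,d\gamma_t$, which is locally Lipschitz on $(0,1]$. Since $\varepsilon_t'/\varepsilon_t=\theta/(2t)$, the envelope theorem gives, almost everywhere,
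$$2\varepsilon_t\,\partial_tw=2\varepsilon_t\,\partial_tu(t,\xi)-\frac{\theta|\xi-y|^2}{2t}.$$
Moreover $\partial_t\gamma_t=\frac12\Delta\gamma_t$. Using (4.1) and the definition of $Q_t$, we obtain for almost every $t$
$$2\varepsilon_tV'(t)=\mathbb E\Big[\max_{a\in\mathcal A}(I-a):R\Big]-Q_t-\frac{\theta D_t}{2t}-2\varepsilon_t\int f\,d\nu_t .$$
By Lemma 4.1 and Step 1, the first two terms add up to at most $-2\theta Q_t+\mathbb E\psi(|R|)$. By (4.4),
$$2\varepsilon_tV'(t)\le-\theta(Q_t+H_t)+\mathbb E\psi(|R|)-2\varepsilon_t\int f\,d\nu_t .$$
We have $V(1)=0$. As $w\le u$, we also have $\limsup_{t\downarrow0}V(t)\le u(0,0)$. Dividing by $2\varepsilon_t$ and integrating gives (4.3). ∎

### 4.3 Proof of Theorem 3.1

By translation and scaling, we may take $z=(0,0)$ and $s=1$. On $(0,1)\times\mathbb R^d$, set $\mu:=dt\,\mu_t(dx)$ and $m:=dt\,\gamma_t(dx)$. The two terms in (i) are $H(\mu|m)$ and $H(m|\mu)$.

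**1.** Let $\varphi\in C_c^\infty$, and take $f=-\theta\varphi/2$ and $\varepsilon=1$. We have $\varepsilon_t\le1$, $\psi\le LN$ and $\int_0^1dt/\varepsilon_t\le2$. Hence (4.2) and (4.3) give
$$\int\varphi\,d\mu\le\int_0^1\Big[\int\varphi\,d\nu_t-H_t\Big]dt+\frac{2LN}\theta\le\log\int e^\varphi dm+\frac{2LN}\theta ,$$
where we used (2.3) and Jensen's inequality. Thus $H(\mu|m)\le2LN/\theta$.

**2.** Now let $f>0$ be as in Section 4.2, normalized by $\int f\,d\mu=1$. Then $u(0,0)\le1$. Put
$$k(t,x):=t^{\theta/2}|D^2u(t,x)|,\qquad \widetilde m:=t^{-\theta/2}m .$$
The function $k$ is bounded and does not depend on $\varepsilon$. The measure $\widetilde m\ge m$ has mass at most $2$.

Since $\psi$ is bounded, (2.3) applied to $2\psi(\varepsilon k)/\theta$ gives
$$\int\psi(\varepsilon k)\,d\nu_t\le\frac\theta2H_t+C\int\psi(\varepsilon k)\,d\gamma_t .$$
Insert this in (4.3) and multiply by $\varepsilon$. The entropy term is finite by (4.3), so it can be absorbed:
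$$\int_0^1\Big[t^{-\theta/2}(Q_t+H_t)+\varepsilon\int f\,d\nu_t\Big]dt\le C\Big(\varepsilon+\int\psi(\varepsilon k)\,d\widetilde m\Big).$$
By (2.4),
$$\gamma_t(\varepsilon k>2)\le2(Q_t+H_t),\qquad \gamma_t(\varepsilon^2f>1)\le2\varepsilon^2\int f\,d\nu_t+2H_t .$$
Therefore, for every $\varepsilon\in(0,1]$,
$$\widetilde m(\varepsilon k>2)+m(\varepsilon^2f>1)\le C\Big(\varepsilon+\int\psi(\varepsilon k)\,d\widetilde m\Big). \tag{4.5}$$

**3.** Let $\beta\in(0,\frac12]$. Multiply (4.5) by $\beta\varepsilon^{-1-\beta}$ and integrate over $\varepsilon\in(0,1)$. At each point $(t,x)$,
$$\int_0^\infty\psi(\varepsilon k)\,\varepsilon^{-1-\beta}d\varepsilon=\frac{LN^{1-\beta}}{1-\beta}\,k^\beta\le2LN\,k^\beta .$$
It follows that
$$\int\big((k/2)^\beta-1\big)^+d\widetilde m+\int\big(f^{\beta/2}-1\big)^+dm\le C\beta\Big(1+\int k^\beta d\widetilde m\Big),$$
with $C$ independent of $\beta$. The last integral is finite. For $\beta$ small enough, depending only on $(\lambda,L)$, it is absorbed by the left side. Hence $\int f^\delta dm\le C$ with $\delta:=\beta/2$.

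By homogeneity, (ii) holds for these smooth $f$. Approximation in $L^1(\mu+m)$ extends it to bounded Borel $f\ge0$, and monotone convergence to all Borel $f\ge0$.

Finally, take $f=e^\varphi$ in (ii). Jensen's inequality gives $\int\varphi\,dm\le C+\log\int e^\varphi d\mu$. Thus $H(m|\mu)\le C$. ∎

We shall use the theorem through the following consequence.

**Corollary 4.3.** *Given $\eta,C_0>0$, there is $\eta'=\eta'(\eta,C_0,\lambda,L)>0$ with the following property. If $\mathbb P,\mathbb P'\in\mathcal P$ and $\varphi\ge0$ satisfy $\langle\varphi\rangle^{\mathbb P}_{z,s}\le\eta'$, then $\langle\varphi\wedge1\rangle^{\mathbb P'}_{z,s}\le\eta$. If moreover $\langle\varphi^4\rangle^{\mathbb P'}_{z,s}\le C_0$, then $\langle\varphi^2\rangle^{\mathbb P'}_{z,s}\le\eta^2$.*

*Proof.* We drop the subscripts. By (ii), $\langle\varphi\wedge1\rangle^I\le C\eta'^{\,\delta}$. By (i) and (2.3), for every $n\ge1$,
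$$n\,\langle\varphi\wedge1\rangle^{\mathbb P'}\le C+\log\big(1+e^n\langle\varphi\wedge1\rangle^I\big).$$
Choose $n$ large and then $\eta'$ small. The last claim follows from $\varphi^2\le n^2(\varphi\wedge1)+\varphi^4/n^2$. ∎

## 5 Hölder estimates

*Proof of Theorem 3.4.* We normalize $\|u\|_\infty+K\le1$.

**1.** Let $|x-x'|\le\sqrt s$ and $\mathbb P,\mathbb P'\in\mathcal P$. Let $\pi_r$ be the law of $x+X_r$ under $\mathbb P$, and $\pi_r'$ the law of $x'+X_r$ under $\mathbb P'$. We claim that, for some $c\in(0,\frac12]$,
$$\frac1s\int_0^s{\rm TV}(\pi_r,\pi'_r)\,dr\le1-c. \tag{5.1}$$
Take $s=1$. Let $\pi,\pi'$ be the two occupation measures on $(0,1)\times\mathbb R^d$. Let $m,m'$ be those of Brownian motion started at $x$ and $x'$. Then
$${\rm TV}(m,m')\le\int_0^1(2\pi r)^{-1/2}dr<\frac45 .$$
So every Borel set $E$ satisfies $m(E^c)\ge\frac1{10}$ or $m'(E)\ge\frac1{10}$. By Theorem 3.1 (ii), $\pi(E^c)+\pi'(E)\ge c$. That is, $\pi(E)-\pi'(E)\le1-c$, which proves (5.1).

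**2.** Suppose that $u(t,\cdot)$ has modulus $(A,B)$ for all $t\le T$, with $A\le2$ and $B\ge1$. Let $t\le T-s$ and $|x-x'|\le\sqrt s$.

By (2.1), the $1$-Wasserstein distance between $\pi_r$ and $\pi_r'$ is at most $(1+2L)\sqrt s$ for $r\le s$. By (2.5),
$$\int u(t+r,\cdot)\,d(\pi_r-\pi'_r)\le A\,{\rm TV}(\pi_r,\pi'_r)+(1+2L)B\sqrt s .$$
Average in $r$, and use (5.1) and (3.1):
$$u(t,x)-u(t,x')\le(1-c)A+(3+2L)B\sqrt s .$$
Choose $\sqrt s:=cA/((6+4L)B)$. The right side then equals $A':=(1-c/2)A$. Chaining along segments shows that $u(t,\cdot)$ has modulus $(A',B')$ for $t\le T-s$. Here $B':=A'/\sqrt s=bB$, and $b\ge2$ depends only on $(\lambda,L)$.

**3.** Start from $(A,B,T)=(2,1,1)$ and iterate. The successive values of $s$ have sum at most $\frac12$. Hence, for $t\le\frac12$,
$$|u(t,x)-u(t,x')|\le\inf_{n\ge0}\big\{2(1-c/2)^n+b^n|x-x'|\big\}\le C|x-x'|^\alpha .$$

**4.** Assume (3.2), and fix $z=(t,x)$ and $s$. The function $\widetilde u(r,y):=(1-r/s)\,u(t+r,y)$ vanishes at $r=s$. In the viscosity sense, it satisfies
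$$\partial_r\widetilde u+F^-(D^2\widetilde u)+f\le0$$
for every bounded Lipschitz $f\le u(t+\cdot,\cdot)/s-K$. The comparison principle for this Bellman equation [17] gives
$$u(z)\ge\inf_{\mathbb P\in\mathcal P}\mathbb E^{\mathbb P}\int_0^sf(r,x+X_r)\,dr .$$
Let $f$ increase locally uniformly to $u(t+\cdot,\cdot)/s-K$. Since $\mathcal P$ is tight and $s\le\sqrt s$, we obtain the first inequality in (3.1). The second follows by considering $-u$. ∎

*Proof of Theorem 3.7 (i).* The solution satisfies (3.2) with $K=|F(0)|$. The differences $u(t,x+h)-u(t,x)$ satisfy (3.2) with $K=0$; see [5, Theorem 5.3] and [27].

Suppose that $u$ is $\beta$-Hölder in $x$ up to some time. Apply Theorem 3.4, after rescaling, to these differences divided by $|h|^\beta$. Up to a slightly earlier time, the second differences of $u$ are then $O(|h|^{\alpha+\beta})$. By the one-dimensional lemma [5, Lemma 5.6], $u$ is $(\alpha+\beta)$-Hölder if $\alpha+\beta<1$, and Lipschitz if $\alpha+\beta>1$. We decrease $\alpha$ if necessary to avoid equality.

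After a number of steps depending only on $\alpha$, we reach $\beta=1$. One more application bounds the $\alpha$-Hölder norm of $\partial_eu$ for every unit vector $e$. ∎

## 6 Second order estimates

We now prove Theorem 3.7 (ii). Changing $u$ to $-u$ if needed, we assume that $F$ is convex.

We first reduce to smooth solutions. Mollifying $F$ preserves convexity and Assumption 3.6. The solutions of the mollified equations with terminal value $u(\frac34,\cdot)$ converge uniformly to $u$. They are smooth by the classical theory. Adding a linear function of time and rescaling, it suffices to estimate $D^2u(0,\cdot)$ when:

- $F$ is smooth and $F(0)=0$;
- $u$ is smooth with bounded derivatives on $[0,4]\times\mathbb R^d$, and $|u|\le1$.

### 6.1 Auxiliary results

Write $\Gamma:=D^2u$. For $a\in\mathcal A$, set $g_a(M):=F(M)-\frac12a:M$. This function is $L$-Lipschitz. If $a=2DF(M_0)$, it attains its minimum at $M_0$. The equation reads
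$$\big(\partial_t+\tfrac12a:D^2\big)u=-g_a(\Gamma). \tag{6.1}$$

Let $a^*:=2DF(\Gamma)$ and $\mathcal L:=\partial_t+\frac12a^*:D^2$. Let $\mathbb P_z\in\mathcal P$ be the law of the increments of the $\mathcal L$-diffusion started at $z$. Differentiating the equation gives $\mathcal L\,\partial_tu=0$ and, by convexity, $\mathcal L\,\partial^2_{ee}u\le0$ for every vector $e$. With (6.1), this shows that
$$g_a(\Gamma)(t+r,x+X_r)\ \text{ is a $\mathbb P_z$-submartingale, for every }a\in\mathcal A. \tag{6.2}$$

Next, let $V$ be a matrix field with $(\partial_t+\frac12a:D^2)V=0$ and $|DV|\le B$ on $[t,t+r]\times\mathbb R^d$. Then
$$\mathbb E^{\mathbb P}|V(t+r,x+X_r)-V(t,x)|^4\le CB^4r^2\quad\text{for all }\mathbb P\in\mathcal P. \tag{6.3}$$
Indeed, (2.1) allows us to replace $X$ by $a^{1/2}W$, and the BDG inequality then applies.

Define $\Gamma_s(t,x):=S_s[\Gamma(t+s,\cdot)](x)$. We call the pair $(z,s)$ *$\Theta$-flat* if
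$$\sqrt s\,|D\Gamma_s(z)|\le\Theta\qquad\text{and}\qquad\big\langle|\Gamma-\Gamma_s(z)|^2\big\rangle^a_{z,s}\le\Theta^2\ \text{ for some }a\in\mathcal A. \tag{6.4}$$
Replacing $(u,F)$ by $(u/\Theta,F(\Theta\,\cdot)/\Theta)$ reduces $\Theta$ to $1$. Parabolic scaling reduces $s$ to $1$. Both operations preserve Assumption 3.6. The bound $|u|\le1$ is not used in the next three lemmas.

**Lemma 6.1.** *Let $a\in\mathcal A$, $c_0\in\mathbb R$, $\Lambda\ge2$ and $s':=\lambda\Lambda s/2$. Assume that*
$$\big\langle|g_a(\Gamma)-c_0|^2\big\rangle^{\mathbb P}_{z,\Lambda s}\le\eta^2\ \text{ for all }\mathbb P\in\mathcal P,\qquad \sqrt{s'}\,\big\|D^3S_{s'}u(t+\Lambda s,\cdot)\big\|_\infty\le\Theta .$$
*Then $(z,s)$ is $C(\Theta\Lambda^{-1/2}+\Lambda\eta)$-flat.*

*Proof.* Take $z=(0,0)$ and $s=1$, and put $G:=g_a(\Gamma)-c_0$. By (6.1), $u=u_1+u_2$, where
$$u_1(t,\cdot):=S^a_{\Lambda-t}u(\Lambda,\cdot)+c_0(\Lambda-t),\qquad u_2(t,\cdot):=\int_t^\Lambda S^a_{r-t}G(r,\cdot)\,dr .$$

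For $t\le1$ we have $(\Lambda-t)a\ge s'I$, so $|D^3u_1|\le C\Theta\Lambda^{-1/2}$. By (6.3) with $V=D^2u_1$, the contribution of $u_1$ to both quantities in (6.4) is of the announced size.

For $u_2$, apply the hypothesis to the law with diffusion matrix $I$ on $[0,1]$ and $a$ afterwards. This gives $\int u_2(1,\cdot)^2d\gamma_1\le\Lambda^2\eta^2$. By (2.2), the second and third derivatives of $S_1u_2(1,\cdot)$ at $0$ are at most $C\Lambda\eta$. It remains to check that
$$\int_0^\Lambda\mathbb E\big|D^2u_2(t,a^{1/2}W_t)\big|^2dt\le\frac8{\lambda^2}\int_0^\Lambda\mathbb E\,G(t,a^{1/2}W_t)^2dt .$$
A linear change of variables accounts for the factor $\lambda^{-2}$ and reduces the claim to $a=I$.

Expand $G(t,\cdot)$ in the space-time Hermite polynomials, with symmetric tensor coefficients $G_k(t)$. The coefficients of $u_2$ are $U_k(t)=\int_t^\Lambda G_k$. We have
$$\mathbb E\,G^2=\sum_kk!\,t^k|G_k|^2,\qquad \mathbb E|D^2u_2|^2=\sum_{k\ge2}k(k-1)\,k!\,t^{k-2}|U_k|^2 .$$
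Hardy's inequality gives $\int t^{k-2}|U_k|^2dt\le4(k-1)^{-2}\int t^k|G_k|^2dt$. We conclude because $4k/(k-1)\le8$. ∎

**Lemma 6.2.** *Fix $T$ and $s_0$. Assume that every pair $(z,s)$ with $t+s=T$ and $s\le s_0$ is $1$-flat. For such a pair, set $a:=2DF(\Gamma_s(z))$ and $G:=g_a(\Gamma)-g_a(\Gamma_s(z))$. Then $G\ge0$, and*
$$\mathbb E^{\mathbb P}\,G(t+r,x+X_r)^4\le C\quad\text{for all }r\le s/2\text{ and }\mathbb P\in\mathcal P.$$

*Proof.* Let $V(t,x):=\Gamma_{T-t}(t,x)$, which solves the backward heat equation. Let $B<\infty$ be the supremum of $g_b(\Gamma)-g_b(V)$ over $b\in\mathcal A$ and $t\in[T-s_0,T)$. By the definition of $B$,
$$g_b(\Gamma)-g_b(V(z))\le B+L|V-V(z)|. \tag{6.5}$$
By flatness and (6.3), $\mathbb E^{\mathbb P}|V(t+r,x+X_r)-V(z)|^4\le C$ for $r\le s/2$. It therefore suffices to prove that $B\le C$.

Suppose that $B\ge1$. For given $b$ and $z$, set $s:=T-t$ and
$$\varphi:=\big(g_b(\Gamma)-g_b(V(z))\big)^+/B .$$
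By (6.5), $\langle\varphi^4\rangle^{\mathbb P_z}_{z,s/2}\le C$. Also $\varphi\le L|\Gamma-V(z)|/B$, so flatness gives $\langle\varphi\rangle^{a'}_{z,s/2}\le C/B$ for some $a'\in\mathcal A$.

If $B$ exceeds a constant depending on $(\lambda,L)$, Corollary 4.3 yields $\langle\varphi\rangle^{\mathbb P_z}_{z,s/2}\le\frac12$. Then (6.2) gives $g_b(\Gamma(z))-g_b(V(z))\le B/2$ for all $b$ and $z$, a contradiction. ∎

### 6.2 Improvement of flatness

**Lemma 6.3.** *There is $\rho_*\in(0,\frac14]$ with the following property. If all pairs with $s\le s_0$ and $t+s\le T$ are $\Theta$-flat, then all pairs with $s\le\rho_*s_0$ and $t\le T-s_0$ are $\Theta/2$-flat.*

*Proof.* We may take $\Theta=s_0=1$ and, after a translation, $z=(0,0)$. We write $\mathbb E_z$ for the expectation under $\mathbb P_z$.

**1.** Let $a$ and $G$ be given by Lemma 6.2 for the pair $(z,1)$. We show that $G$ is nearly constant at some scale. Precisely, for each $\eta>0$ there is $\rho_0=\rho_0(\eta,\lambda,L)>0$ such that, for some $\rho\in[\rho_0,\frac12]$ and $c_0\in\mathbb R$,
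$$\big\langle|G-c_0|^2\big\rangle^{\mathbb P}_{z,\rho}\le\eta^2\quad\text{for all }\mathbb P\in\mathcal P. \tag{6.6}$$

The function $e(r):=\mathbb E_zG(r,X_r)$ is nondecreasing and takes values in $[0,C]$ on $[0,\frac12]$. Let $\kappa\in(0,\frac12]$ and $r_j:=\kappa^{2j}/2$. For some $j<\lceil1/\kappa\rceil$,
$$e(r_j)-e(r_{j+1})\le C\kappa .$$
Set $\rho:=\kappa r_j$. For $n\in[1,\infty]$ and $r\le r_j$, define
$$v_n(r,y):=\mathbb E_{(r,y)}\big[(G\wedge n)(r_j,y+X_{r_j-r})\big].$$
By (6.2), $v_\infty\ge G$. Hence, for $r\in[\kappa\rho,\rho]$,
$$\mathbb E_z|v_\infty-G|(r,X_r)=e(r_j)-e(r)\le C\kappa,\qquad \mathbb E_z|v_\infty-v_n|(r,X_r)\le C/n .$$

For finite $n$, the Markov property shows that $v_n$ satisfies (3.1) with $K=0$. Apply Theorem 3.4 on $[0,r_j]$. For $r\le\rho$, the function $v_n(r,\cdot)$ then has modulus $(A,A/\sqrt\rho)$ with $A=Cn\kappa^{\alpha/2}$. Its mean under the law of $X_r$ is $c_0:=v_n(z)\in[0,C]$. By (2.5), (2.1) and the Gaussian Poincaré inequality,
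$$\mathbb E_z|v_n(r,X_r)-c_0|\le Cn\kappa^{\alpha/2}.$$
Take $n=\kappa^{-\alpha/4}$. The times $r<\kappa\rho$ contribute at most $C\kappa$ to the average, so
$$\langle|G-c_0|\rangle^{\mathbb P_z}_{z,\rho}\le C\kappa^{\alpha/4}.$$
For $\kappa$ small, (6.6) follows from Corollary 4.3 and the fourth moment bound of Lemma 6.2.

**2.** Let $\Lambda_1\ge2$ and $s_1:=\rho/\Lambda_1$. By (6.6), the flatness hypothesis and Lemma 6.1, the pair $(z,s_1)$ is $\eta_1$-flat, where
$$\eta_1:=C(\Lambda_1^{-1/2}+\Lambda_1\eta).$$
Let $a_1$ and $G_1$ be given by Lemma 6.2 for this pair. Then $0\le G_1\le L|\Gamma-\Gamma_{s_1}(z)|$. By Corollary 4.3 and the fourth moment bound, $\langle G_1\rangle^{\mathbb P_z}_{z,s_1/2}$ is as small as we wish if $\eta_1$ is small.

By (6.2), $s\mapsto\langle G_1\rangle^{\mathbb P_z}_{z,s}$ is nondecreasing, so this smallness holds at every smaller scale. We apply Corollary 4.3 once more. Given $\eta_2>0$, for $\eta_1$ small enough,
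$$\langle G_1^2\rangle^{\mathbb P}_{z,s}\le\eta_2^2\quad\text{for all }s\le s_1/2\text{ and }\mathbb P\in\mathcal P.$$

**3.** Let $\Lambda_2\ge2$. By Lemma 6.1 with the matrix $a_1$, the pair $(z,s)$ is $C(\Lambda_2^{-1/2}+\Lambda_2\eta_2)$-flat for all $s\le s_1/(2\Lambda_2)$. Choose $\Lambda_2$, $\eta_2$, $\eta_1$, $\Lambda_1$ and $\eta$, in this order, so that this constant is at most $\frac12$. The lemma holds with $\rho_*:=\rho_0/(2\Lambda_1\Lambda_2)$. ∎

### 6.3 Proof of Theorem 3.7 (ii)

**1.** Let $a_0:=2DF(0)$ and $G_0:=g_{a_0}(\Gamma)\ge0$. We first bound $B:=\sup\,(4-t)G_0(t,x)$, which is finite.

Fix $z$ with $t<4$, and set $s:=(4-t)/2$ and $\varphi:=sG_0/B$. Then $\varphi\le1$ on $[t,t+s]\times\mathbb R^d$. By (6.1) and $|u|\le1$, we have $\langle\varphi\rangle^{a_0}_{z,s}\le2/B$. If $B$ is large, Corollary 4.3 gives $\langle\varphi\rangle^{\mathbb P_z}_{z,s}\le\frac14$. Then (6.2) gives $(4-t)G_0(z)\le B/2$ for all $z$, a contradiction. Hence $G_0\le C$ for $t\le3$.

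**2.** For $t\le2$, equation (6.1) gives
$$u(t,\cdot)=S^{a_0}_{3-t}u(3,\cdot)+\int_t^3S^{a_0}_{r-t}G_0(r,\cdot)\,dr .$$
By (2.2) and $a_0\ge\lambda I$, for $s\le1$,
$$|D^3S_su(t,\cdot)|\le C+C\int_0^\infty(s+r)^{-3/2}dr\le Cs^{-1/2}.$$
By Lemma 6.1 with $\Lambda=2$, all pairs with $s\le\frac12$ and $t+s\le\frac32$ are $C$-flat.

We now iterate Lemma 6.3. The total loss of time is at most $\frac12\sum_n4^{-n}=\frac23$. Hence there is $\beta\in(0,\frac12)$ such that $(z,s)$ is $Cs^\beta$-flat whenever $t=0$ and $s\le\frac12$.

**3.** Fix such a pair. For $n\ge1$, set
$$\varphi:=\frac{|\Gamma-\Gamma_s(z)|}{ns^\beta},\qquad \varphi':=\frac{|\Gamma-\Gamma_{s/2}(z)|}{ns^\beta}.$$
By flatness and Corollary 4.3, we have $\langle\varphi\wedge1+\varphi'\wedge1\rangle^I_{z,s/2}<1$ for some $n=n(\lambda,L)$. So there is a point where both functions are less than $1$, and
$$|\Gamma_s(z)-\Gamma_{s/2}(z)|\le2ns^\beta .$$
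Summing over dyadic scales gives $|\Gamma(z)-\Gamma_s(z)|\le Cs^\beta$.

Since $|\Gamma_{1/2}|\le C$ by (2.2), we obtain $|\Gamma(0,\cdot)|\le C$. Since $|D\Gamma_s(0,\cdot)|\le Cs^{\beta-1/2}$, the choice $s=|x-x'|^2\le\frac12$ gives
$$|\Gamma(0,x)-\Gamma(0,x')|\le C|x-x'|^{2\beta}.$$
Decreasing $\alpha$ if necessary completes the proof. ∎

## 7 Connection to second order backward SDE with random terminal time

Let $O\subset\mathbb R^d$ be bounded and open, and let $\tau$ be the exit time of $x+X$ from $O$. Let $g$ be a bounded Borel function. Consider the 2BSDE of [18] with terminal value $g(x+X_\tau)$ and Borel generator $\Phi(x+X_t,y,z,\widehat\sigma_t)$. We assume that:

- $\Phi$ is $L$-Lipschitz in $(y,\sigma^\top z)$, and $y\mapsto\Phi+\mu_0y$ is nonincreasing for some $\mu_0>0$;
- whenever $\Phi(x,0,0,\sigma)$ is finite, $\sigma\sigma^\top\in\mathcal A$ and $|\Phi(x,0,0,\sigma)|\le L$;
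- for each $x$, the set $\mathcal P(x)\subset\mathcal P$ of laws along which the generator is finite is nonempty.

No continuity in $x$ is required, either of $\Phi$ or of its domain. The integrability conditions of [18] hold with any weight exponent in $(-\mu_0,0)$.

Let $\mathbb Y^{\mathbb P}[\xi,\sigma_0]$ be the expected initial value of the backward SDE under $\mathbb P$ with terminal value $\xi$ at the stopping time $\sigma_0$. The solution of the 2BSDE is constructed in [18] from the value function
$$v(x):=\sup_{\mathbb P\in\mathcal P(x)}\mathbb Y^{\mathbb P}\big[g(x+X_\tau),\tau\big].$$
By comparison with constants, $|v|\le M:=\|g\|_\infty\vee(L/\mu_0)$.

**Proposition 7.1.** *If $x,x'\in O$ are at distance at least $\rho$ from $\partial O$, then*
$$|v(x)-v(x')|\le C(\lambda,L,M)\,\Big(\big(1+\sqrt d/\rho\big)\,|x-x'|\Big)^\alpha .$$

The length $\rho/\sqrt d$ is the natural one. In the unit ball, the harmonic extension of ${\rm sgn}(x_1)$ has a gradient of order $\sqrt d$ at the center.

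*Proof.* In this proof, constants may also depend on $M$. Let $r\le1$ and $\tau_r:=r\wedge\tau$. By [18, Section 6.3], $v$ is universally measurable, and for all $\mathbb P\in\mathcal P(x)$,
$$\mathbb Y^{\mathbb P}\big[g(x+X_\tau),\tau\big]\le\mathbb Y^{\mathbb P}\big[v(x+X_{\tau_r}),\tau_r\big]\le v(x).$$
The solution $(\mathcal Y,\mathcal Z)$ of the backward SDE in the middle satisfies $|\mathcal Y|\le M$. Itô's formula for $\mathcal Y^2$ gives $\mathbb E^{\mathbb P}\int_0^{\tau_r}|\widehat\sigma^\top\mathcal Z|^2dt\le C$. Hence the middle term differs from $\mathbb E^{\mathbb P}v(x+X_{\tau_r})$ by at most $C\sqrt r$.

Let $\zeta:=1\wedge{\rm dist}(\cdot,O^c)/\rho$ and $u:=\zeta v$, with $u=0$ outside $O$. Distinguishing the cases $\tau>r$ and $\tau\le r$, we find
$$\big|u(x+X_r)-\zeta(x)\,v(x+X_{\tau_r})\big|\le\frac{3M}\rho\sup_{t\le r}|X_t| .$$
The expectation of the right side is at most $C\sqrt{dr}/\rho$. For $x\notin O$, the same bound holds for $\mathbb E^{\mathbb P}|u(x+X_r)|$.

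Therefore $u$ satisfies (3.1) with $K=C\omega$, where $\omega:=1+\sqrt d/\rho$. For the upper inequality we take $\mathbb P$ nearly optimal for $v(x)$. For the lower one, any $\mathbb P\in\mathcal P(x)$ will do.

The rescaled function $u(\cdot/\omega)$ then satisfies (3.1) with $K=C$. We conclude by Theorem 3.4, since $\zeta(x)=\zeta(x')=1$. ∎

**Remark 7.2.** Theorem 3.7 also provides the second order component of the solution. Let $F(M)=\max_{a\in\mathcal A_0}\frac12a:M$, with $\mathcal A_0\subset\mathcal A$ compact and convex. Let $u$ solve $\partial_tu+F(D^2u)=0$ with $u(T,\cdot)=g$ bounded and uniformly continuous. By Itô's formula, the 2BSDE with terminal value $g(X_T)$ and volatility set $\mathcal A_0$ is solved by
$$Y_t=u(t,X_t),\qquad Z_t=Du(t,X_t),\qquad dK_t=\big(F(\Gamma_t)-\tfrac12\widehat a_t:\Gamma_t\big)dt,\qquad\Gamma_t=D^2u(t,X_t).$$
By scaling, $|\Gamma_t|+dK_t/dt\le C(\lambda,L)\,\|g\|_\infty/(T-t)$ in every dimension.
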